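\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\K{\mathbb{K}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\cH{\mathcal{H}}
\def\cG{\mathcal{G}}
\def\cF{\mathcal{F}}
\def\eps{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}

\title[Typical Bernoulli convolutions in $\R^d$]{H\"older densities for typical Bernoulli convolutions in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Bernoulli convolution in $\R^d$ is the law of a series $\sum_k M^kX_k$, where $M$ is a matrix of spectral radius less than one and the $X_k$ are independent with a common finitely supported distribution $p$. Such a measure can have a bounded density only if $|\det M|\ge\max p$. We prove that, for every $d$ and every $p$, it has a H\"older continuous density for Lebesgue almost every $M$ with $|\det M|>\max p$. No transversality, conformality or norm condition is assumed. For any fixed set of $N$ digits, we deduce that the attractor has stable interior for an open set of matrices of full measure in the region $N|\det M|>1$. The main step is a bound on overlaps and tangencies that holds at every point of the attractor.
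\end{abstract}

\maketitle

\section{Introduction}

Bernoulli convolutions are the basic examples of self-affine measures with overlaps. In this paper we determine when a typical one has a continuous density. Let $D\subset\R^d$ be a finite set of at least two \emph{digits}, let $p=(p_a)_{a\in D}$ be a positive probability vector, and let $\mathcal M$ be the set of invertible real $d\times d$ matrices of spectral radius less than one. For $M\in\mathcal M$, let $\mu_M$ be the law of
\[
\sum_{k\ge0}M^kX_k,
\]
where $X_0,X_1,\dots$ are independent with law $p$. The support $K_M$ of $\mu_M$ is the attractor of the maps $F_a(x)=a+Mx$, $a\in D$.

\subsection{The regularity problem}

The set $F_a^n(K_M)$ has mass at least $p_a^n$ and volume $|\det M|^n\vol(K_M)$. Hence a bounded density is possible only if
\begin{equation}\label{eq:nec}
|\det M|\ge\max_a p_a .
\end{equation}
The problem is whether this is the only obstruction for typical $M$.

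For two equally likely digits the threshold in \eqref{eq:nec} is $1/2$. On the line, continuity for almost every parameter has been known above $1/\sqrt2$ since the work of Solomyak \cite{Sol}. Between $1/2$ and $1/\sqrt2$, Shmerkin \cite{Shm19} obtained densities in $L^q$ for all finite $q$. In higher dimensions, where the eigenvalues generally have different moduli, much less is known. Even for the weaker conclusion that $K_M$ has interior, the general theorem of Hare and Sidorov \cite{HS} requires $|\det M|\ge2^{-1/d}$.

We present three results. The first shows that \eqref{eq:nec} is the exact threshold for a H\"older density, for all $d$, $D$ and $p$ and almost every $M$ (Theorem \ref{thm:main}). The second, on which the first rests, bounds the largest overlap and the largest tangential overlap at a typical parameter (Theorem \ref{thm:exp}). The third shows that the attractor typically has interior that persists under perturbation (Theorem \ref{thm:cover}). The proofs use only standard measure theory.

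\section{Definitions and first results}

Our main theorem is the following.

\begin{thm}\label{thm:main}
Let $d\ge1$, and let $D$ and $p$ be as above. For Lebesgue almost every $M\in\mathcal M$ with $|\det M|>\max_ap_a$, the measure $\mu_M$ is absolutely continuous and has a H\"older continuous density on $\R^d$.
\end{thm}

We prove a more precise statement, in which only the eigenvalues vary.

\subsection{Diagonal coordinates}

Let $\A=\K_1\times\dots\times\K_r$, where each $\K_j$ is $\R$ or $\C$, of real dimension $d_j$, and $\sum_jd_j=d$. Elements of $\A$ are multiplied coordinatewise. Put $|x|=\max_j|x_j|$ and $B_R=\{x:|x|\le R\}$. Multiplication by $z\in\A$ is a linear map $M_z$, which scales volume by
\[
J(z)=\prod_j|z_j|^{d_j}.
\]
We consider digit sets $D\subset\A$ and parameters $z$ subject to two conditions:
\begin{enumerate}
\item[(A1)] distinct digits differ in every coordinate;
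\item[(A2)] $|z|<1$ and $J(z)>e^{-h}$, where $e^{-h}=\max_ap_a$.
\end{enumerate}

For a word $u=u_0\dots u_{n-1}\in D^n$, let $P_u(z)=\sum_{k<n}u_kz^k$. The $j$th coordinate of $P_u$ is a polynomial in $z_j$, and $P_u'$ denotes the coordinatewise derivative. The symbols $\PP$ and $\E$ refer to words whose letters are independent with law $p$. Two random words are always taken to be independent.

\subsection{Convergence to the density}

The transfer operator $L_z$ and its powers are given by
\[
L_z^n\varphi(x)=J(z)^{-n}\,\E\,\varphi\bigl(z^{-n}(x-P_u(z))\bigr),\qquad u\in D^n .
\]
This operator is positive and preserves integrals.

\begin{thm}\label{thm:diag}
Assume (A1), and let $\varphi:\A\to\R$ be Lipschitz with compact support. For almost every $z$ satisfying (A2), the measure $\mu_{M_z}$ has a H\"older continuous density $f_z$, and $L_z^n\varphi\to(\int\varphi)f_z$ uniformly at an exponential rate.
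\end{thm}

Theorem \ref{thm:diag} is proved in Section \ref{sec:unif}. Theorem \ref{thm:main} is deduced from it in Section \ref{sec:general}.

\section{Overlap exponents}\label{sec:exp}

Assume (A1). Fix $\lambda\in(0,1)$ and $\kappa>0$, and let
\[
Z=\{z\in\A:\ |z|<\lambda,\ J(z)>e^{\kappa-h}\}.
\]
Countably many such regions cover the parameters in (A2), so we may work in one of them. On $Z$ we have $e^{-h}<|z_j|<\lambda$ for every $j$.

Choose $R\ge1$ with $R\ge\max_a|a|/(1-\lambda)$. The maps $F^0_a(x)=a+zx$ send $\Omega^0=B_R$ into itself. For $1\le j\le r$ we also record the $j$th coordinate of the derivative, using the maps
\[
F^j_a(x,y)=(a+zx,\ x_j+z_jy),\qquad (x,y)\in\A\times\K_j .
\]
These send $\Omega^j=B_R\times\{|y|\le R/(1-\lambda)\}$ into itself. The compositions $F_u^j=F^j_{u_0}\circ\dots\circ F^j_{u_{n-1}}$ are $F_u^0(x)=P_u(z)+z^nx$ and
\begin{equation}\label{eq:jet}
F^j_u(x,y)=\bigl(P_u(z)+z^nx,\ P_u'(z)_j+nz_j^{n-1}x_j+z_j^ny\bigr).
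\end{equation}

\begin{defn}
For $0\le j\le r$, a \emph{$j$-fibre of length $n$} is a set of the form $\{u\in D^n:\xi\in F_u^j(\Omega^j)\}$. Let $\Lambda_n^j(z)$ be $J(z)^{-n}$ times the largest probability of such a fibre. The \emph{overlap exponents} are
\[
\omega_j(z)=\inf_{n\ge1}\frac1n\log\Lambda^j_n(z).
\]
\end{defn}

Every $j$-fibre lies in a $0$-fibre, so $\Lambda^j_n\le\Lambda^0_n$. Averaging over $\xi\in B_R$ gives $\Lambda^0_n\ge1$, so $\omega_0\ge0$.

\begin{thm}\label{thm:exp}
There is $\eta>0$ such that, for almost every $z\in Z$,
\[
\omega_0(z)=0\qquad\text{and}\qquad\omega_j(z)\le-3\eta\quad(1\le j\le r).
\]
\end{thm}

The first assertion says that no point is covered exponentially more than the average point. The second says that, at every point, the words sharing a derivative have exponentially less than this average weight. It takes the place of a transversality hypothesis. The proof is in Section \ref{sec:expproof}.

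\section{Stable interior}

We use the following notion from the theory of blenders \cite{BCP,NP}.

\begin{defn}
The pair $(M,D)$ has the \emph{covering property} if there is a non-empty bounded open set $G$ with $\overline G\subset\bigcup_{a\in D}(a+MG)$.
\end{defn}

Iterating the inclusion shows that $G\subset K_M$. By compactness, the same $G$ works after any small perturbation of the affine maps. The covering property therefore gives stable interior.

\begin{thm}\label{thm:cover}
Let $D\subset\R^d$ have $N\ge2$ elements. The matrices $M\in\mathcal M$ for which $(M,D)$ has the covering property form an open subset of $\{M\in\mathcal M:N|\det M|>1\}$. This subset has full measure there, and in particular is dense.
\end{thm}

\section{Examples}

\begin{example}[Real and complex series]
Let $D=\{-1,1\}$, with weights $\pi$ and $1-\pi$. The law of $\sum\pm z^k$ has a H\"older density for almost every real $z$ with $\max(\pi,1-\pi)<|z|<1$. It has a H\"older density in the plane for almost every complex $z$ with $\max(\pi,1-\pi)<|z|^2<1$.
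\end{example}

\begin{example}[Simultaneous expansions]
Let $\A=\R^d$ and $D=\{\pm(1,\dots,1)\}$, with equal weights. For almost all bases $\beta_1,\dots,\beta_d>1$ with $\beta_1\cdots\beta_d<2$, the vector
\[
\Bigl(\sum_k\epsilon_k\beta_1^{-k},\dots,\sum_k\epsilon_k\beta_d^{-k}\Bigr),\qquad\epsilon_k=\pm1,
\]
has a H\"older density. In particular, an open set of $d$-tuples can be expanded in the $d$ bases with a single sequence of signs. The bound $2$ is optimal for every $d$.
\end{example}

\begin{example}[Control with a fixed set of inputs]
Consider $x_{n+1}=Hx_n+c_n+e_n$, where $H$ is an expanding matrix, the control $c_n$ belongs to a prescribed $N$-point set $\mathcal C$, and $e_n$ is a small disturbance. Apply Theorem \ref{thm:cover} with $M=H^{-1}$ and $D=-\mathcal C$. For almost every $H$ with $|\det H|<N$, a memoryless feedback keeps the state in $H^{-1}\overline G$ under all sufficiently small disturbances. Thus the volume bound on the data rate \cite{WB} is typically attained without any freedom to design the inputs.
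\end{example}

\section{Discussion of methods and related work}

Erd\H{o}s \cite{Erd} showed that the classical Bernoulli convolution is singular at reciprocals of Pisot numbers, so exceptional parameters do occur. Solomyak \cite{Sol} proved that it has an $L^2$ density for almost every parameter in $(1/2,1)$. Writing the measure as a convolution of two such measures gives continuity above $1/\sqrt2$. Peres and Schlag \cite{PS} obtained fractional derivatives in $L^2$. Building on Hochman \cite{Hoc}, Shmerkin \cite{Shm19} obtained $L^q$ densities for all $q<\infty$ outside a zero-dimensional set of parameters. The continuity statement in that paper again requires a parameter above $1/\sqrt2$. For explicit parameters, the preprint \cite{Rat} gives all finite $L^q$ at every rational in $(1/2,1)$, and Kittle and Kogler \cite{KK} give examples with continuous density.

In higher dimensions, Shmerkin and Solomyak \cite{SS} proved absolute continuity of typical complex Bernoulli convolutions. Corso and Shmerkin \cite{CS} extended the $L^q$ theory to self-similar measures in $\R^d$. For diagonal matrices there are strong results on dimension \cite{Rap}. The interior problem for two digits was studied in \cite{Shm06,Gun,DJK,HS}. Hare and Sidorov \cite{HS} asked whether their bound $2^{-1/d}$, which holds whenever the digit is a cyclic vector, can be made independent of $d$. Theorem \ref{thm:cover} gives the optimal constant $1/2$ outside a relatively closed null set of matrices. A different line of work fixes matrices of norm less than $1/2$ and varies the translations. There Feng and Feng \cite{FF} obtain interior for commuting matrices $T_i$ when $\sum_i|\det T_i|^2>1$.

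Several ingredients of our proof have precedents. Integrating over the parameter one pair of words at a time is the transversality method \cite{PoS,Sol,PS}. That an extremal fibre stays extremal at intermediate scales is a theme in work on Furstenberg's intersection conjecture \cite{Fur,Shm19,Wu,Aus}. Lemma \ref{lem:remez} is a sublevel estimate of Remez type, as used in \cite{KM}. Using fine perturbations of the parameters as fresh randomness to produce interior goes back to Moreira and Yoccoz \cite{MY}.

What we add are two recursions. The first, \eqref{eq:amp}, increases the decay exponent of the set of heavy words by a fixed amount at each step, until that set is empty. The second, \eqref{eq:square}, squares the volume of a bad set while multiplying the word length by less than two.

\subsection{Limitations and further questions}

The theorems say nothing about any particular matrix. The proof also needs all the eigenvalues to vary. It therefore does not cover one-parameter families in $\R^d$ with $d\ge2$, such as the fat Sierpi\'nski gaskets. We do not determine the best H\"older exponent.

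\section{Overlap exponents (proofs)}\label{sec:expproof}

A constant is \emph{structural} if it depends only on $\A,D,p,\lambda,\kappa$. Constants implicit in $\lesssim$, in $O(\cdot)$ and in the phrase ``$n$ large'' may also depend on fixed data: the sets $U,U'$ and the number $\omega$ introduced below, and fixed radii and test functions. They never depend on words, lengths, points, or the tolerances $T$ and $t$.

For a pair of words we write $\Delta=P_u-P_v$. Each derivative of $P_u$ is bounded on $B_{(1+\lambda)/2}$, uniformly in $u$.

\subsection{Preliminaries}

Put $V(z,n)=z+z^nB_1$. If $z_*\in Z$, $z\in z_*+z_*^nB_2$ and $k=O(n)$, then $z_j^k/z_{*j}^k=1+O(n\lambda^n)$. On such a box we freely treat $|z_j|^k$ and $J(z)^k$ as constant up to a bounded factor. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:cov}
Let $n$ be large and let $Y\subset Z$ be Borel. If $\vol(Y\cap V(z,n))\le\eps\vol V(z,n)$ for all $z\in Y$, then $\vol Y\lesssim\eps$.
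\end{lemma}

If a concatenation $uv$ lies in the $j$-fibre of $\xi$, then $u$ lies in the fibre of $\xi$ and $v$ lies in the fibre of $(F_u^j)^{-1}\xi$. Hence $\Lambda_n^j$ is submultiplicative in $n$. It is also upper semicontinuous in $z$, because it is a closed condition that a given collection of the sets $F_u^j(\Omega^j)$ has a common point. It follows that
\begin{equation}\label{eq:usc}
\omega_j(z_0)<\omega\ \Longrightarrow\ \Lambda^j_n\lesssim e^{\omega n}\text{ on a neighbourhood of }z_0 .
\end{equation}

For $u,v\in D^n$, write $u\sim^0_{z,T}v$ if $\Delta(z)\in z^nB_T$. For $j\ge1$, write $u\sim^j_{z,T}v$ if in addition $|\Delta_j'(z_j)|\le T|z_j|^n$.

\begin{lemma}\label{lem:basic}
Let $z\in Z$ and $0\le j\le r$.
\begin{enumerate}
\item[(a)] Any two words in a $j$-fibre of length $n$ satisfy $u\sim^j_{z,C_0n}v$, with $C_0$ structural.
\item[(b)] If $T\ge n$, $u\in D^n$ and $S\subset\{v:v\sim^j_{z,T}u\}$, then some $j$-fibre $\cF$ has $\PP(S\cap\cF)\gtrsim T^{-2d}\PP(S)$. In particular, $\PP(S)\lesssim T^{2d}J(z)^n\Lambda_n^j(z)$.
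\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:jet}. For (b), the sets $F_v^j(\Omega^j)$, $v\in S$, all have the same volume. By \eqref{eq:jet} they lie in one box whose volume is $O(T^{2d})$ times as large. Average over $\xi$ in this box.
\end{proof}

\subsection{Heavy words}

Let $U$ be an open ball with closure in $Z$, let $\omega>0$, and assume that
\begin{equation}\tag{H1}\label{H1}
\Lambda^0_n(z)\lesssim e^{\omega n}\qquad(z\in U,\ n\ge1).
\end{equation}
Throughout, $U'$ is an arbitrary compact subset of $U$. Put $W=W(z)=e^\omega J(z)$, so that every fibre of length $n$ has probability $O(W^n)$. The \emph{heavy words} are those that nearly attain this bound:
\[
\cH_n^j(z,T)=\bigl\{u\in D^n:\ \PP(v:v\sim^j_{z,T}u)\ge W(z)^n/T\bigr\}.
\]
This set increases with $T$. Let $A=2d+3$.

\begin{lemma}\label{lem:her}
Fix an integer $b\ge2$. Let $n$ be large, $m=bn$, $T\ge m$ and $z_*\in U'$, and put $\cG=\cH_n^j(z_*,T^{A+1})$. If $z\in V(z_*,n)$ and $u\in\cH^j_m(z,T)$, then there is a $j$-fibre $\cF$ at $z$ with
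\[
\PP\bigl(v\in\cF\cap\cG^b:\ v\sim^j_{z,T}u\bigr)\ge T^{-A}W^m .
\]
Here $\cG^b$ is the set of concatenations of $b$ words from $\cG$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic}(b), there is a fibre $\cF$ in which the words $v\sim^j_{z,T}u$ have probability at least $T^{1-A}W^m$. Cut each $v\in\cF$ into $b$ blocks of length $n$. Each block lies in a fibre determined by the preceding blocks, and that fibre has probability $O(W^n)$. If it contains a word outside $\cH^j_n(z,T^A)$, then by Lemma \ref{lem:basic}(a) its probability is less than $T^{-A}W^n$.

The words of $\cF$ having a block outside $\cH_n^j(z,T^A)$ therefore have probability $O(T^{-A}W^m)$. Removing them leaves probability at least $T^{-A}W^m$.

Finally, $\cH^j_n(z,T^A)\subset\cG$. Indeed, replacing $z$ by $z_*$ changes the $i$th coordinates of $\Delta$ and $\Delta'$ by $O(|z_{*i}|^n)$, and changes $W^n$ by a bounded factor.
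\end{proof}

The following lemma will be applied twice.

\begin{lemma}\label{lem:amp}
Assume \eqref{H1} and fix $j$. Suppose that there are an integer $b\ge2$ and constants $A'\ge1$ and $\gamma,\eps_0>0$ with the following property. For every $U'$, all large $n$, all $z_*\in U'$, and $m=bn\le T\le e^{\eps_0n}$,
\begin{equation}\label{eq:amp}
\avg_{z\in V(z_*,n)}\PP\bigl(\cH^j_m(z,T)\bigr)\le T^{A'}e^{-3\gamma m}\,\PP\bigl(\cH^j_n(z_*,T^{A'})\bigr)^b .
\end{equation}
Then $\omega_j\le\omega-\eps$ almost everywhere on $U$, where $\eps>0$ depends only on $b,A',\gamma,\eps_0$ and $p$.
\end{lemma}

\begin{proof}
Put $\eps_{i+1}=\min\{\eps_i/(bA'),\gamma/A'\}$. We claim that for each $i\ge0$ and almost every $z\in U$,
\begin{equation}\label{eq:Si}
\PP\bigl(\cH^j_n(z,e^{\eps_in})\bigr)\le e^{-i\gamma n}
\end{equation}
for all large multiples $n$ of $b^i$. This is trivial for $i=0$.

Let $Y_n$ be the set of $z\in U'$ for which \eqref{eq:Si} holds at $(i,n)$ and fails at $(i+1,m)$. Take $T=e^{\eps_{i+1}m}$, so that $T^{A'}\le\min(e^{\eps_in},e^{\gamma m})$. For $z_*\in Y_n$, the right side of \eqref{eq:amp} is at most $e^{-(i+2)\gamma m}$. By Markov's inequality, $Y_n$ occupies at most a fraction $e^{-\gamma m}$ of $V(z_*,n)$. Lemma \ref{lem:cov} gives $\vol Y_n\lesssim e^{-\gamma m}$, and the Borel--Cantelli lemma completes the induction.

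Now choose $i$ with $e^{-i\gamma}<\min_ap_a$. Then \eqref{eq:Si} forces $\cH^j_n(z,e^{\eps_in})$ to be empty. By Lemma \ref{lem:basic}(a), every $j$-fibre of length $n$ has probability at most $e^{-\eps_in}W^n$. Thus $\omega_j(z)\le\omega-\eps_i$.
\end{proof}

\subsection{Tangential overlaps}

The next estimate says that, among the parameters where a polynomial is small, its derivative is rarely as small. It is proved in the appendix.

\begin{lemma}\label{lem:remez}
There are structural constants $k\in\mathbb N$ and $C,\rho_0>0$ such that the following holds for each $j\ge1$. Let $\delta$ be a polynomial with coefficients in $\{a_j-a_j':a,a'\in D\}$ and $\delta(0)\ne0$. Let $0<\rho\le\rho_0$, and let $S\subset\{w\in\K_j:|w|\le\lambda\}$ be a Borel set on which $|\delta|,|\delta'|\le\rho$. Then
\[
\vol S\le C\rho^{1/k^2}\vol\bigl\{w\in\K_j:\dist(w,S)\le C\rho^{1/k},\ |\delta(w)|\le C\rho\bigr\}.
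\]
\end{lemma}

\begin{prop}\label{prop:tan}
There is a structural $\eta>0$ such that $\omega_j\le\omega_0-3\eta$ almost everywhere on $Z$, for $1\le j\le r$.
\end{prop}

\begin{proof}
Assume \eqref{H1}. We verify \eqref{eq:amp} with $b=2k$ and a sufficiently small structural $\eps_0$. Write $V=V(z_*,n)$ and $V^+=z_*+z_*^nB_2$, and let $s=\lceil(A+1)\kappa^{-1}\log T\rceil$, which is at most $m$.

In a fibre of length $m$, the words with a prescribed prefix of length $s$ have probability
\[
\lesssim e^{-hs}W^{m-s}\le e^{-\kappa s}W^m\le T^{-A-1}W^m .
\]
Let $\mathcal P$ be the set of pairs $(u,v)\in D^m\times\cG^b$ whose prefixes of length $s$ differ. By Lemma \ref{lem:her}, for $z\in V$,
\begin{equation}\label{eq:pairs}
\PP\bigl(\cH^j_m(z,T)\bigr)\lesssim T^AW^{-m}\,\PP\bigl((u,v)\in\mathcal P:\ u\sim^j_{z,T}v\bigr).
\end{equation}

Fix $(u,v)\in\mathcal P$. By (A1), $\Delta_j(w)=w^{s'}\delta(w)$ with $s'<s$ and $\delta(0)\ne0$. Recall that $|z_j|>e^{-h}$. Hence, if $z\in V$ and $u\sim^j_{z,T}v$, then
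\[
|\delta(z_j)|,\ |\delta'(z_j)|\le\rho:=T^{A_1}|z_{*j}|^m
\]
for a structural $A_1\ge1$. Since $m=2kn$ and $\eps_0$ is small, we have $C\rho^{1/k}\le|z_{*j}|^n$. Applying Lemma \ref{lem:remez} in the $j$th coordinate, with the other coordinates fixed, gives
\[
\vol\{z\in V:u\sim^j_{z,T}v\}\lesssim\rho^{1/k^2}\vol\{z\in V^+:u\sim^0_{z,T^{A_1+1}}v\}.
\]

For fixed $v$ and $z\in V^+$, the relation on the right holds with probability $O(T^{2d(A_1+1)}W^m)$ over $u$, by Lemma \ref{lem:basic}(b). Integrating \eqref{eq:pairs} over $V$, we obtain
\[
\avg_{z\in V}\PP\bigl(\cH^j_m(z,T)\bigr)\le T^{A'}\lambda^{m/k^2}\,\PP(\cG)^b
\]
for a structural $A'\ge A+1$. This proves \eqref{eq:amp} with structural constants.

By Lemma \ref{lem:amp}, $\omega_j\le\omega-3\eta$ almost everywhere on $U$, with $\eta$ structural. Apply this to all rational $\omega>0$ and rational balls $U$ that satisfy \eqref{H1}. By \eqref{eq:usc}, each $z\in Z$ lies in such a ball for every rational $\omega>\omega_0(z)$. The proposition follows.
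\end{proof}

Fix this $\eta$. We will use the further hypothesis
\begin{equation}\tag{H2}\label{H2}
\Lambda_n^j(z)\lesssim e^{(\omega-2\eta)n}\qquad(z\in U,\ n\ge1,\ 1\le j\le r).
\end{equation}
Call a pair $(u,v)$ \emph{$g$-tangent at $z$} if $|\Delta_j'(z_j)|\le|z_j|^g$ for some $j$. If it is not $g$-tangent, then $|\Delta_j'(z_j)|>e^{-hg}$ for every $j$. Since second derivatives are bounded, there is then a structural $c_0>0$ such that
\begin{equation}\label{eq:bilip}
|\Delta_j(w)-\Delta_j(w')|\ge\tfrac12e^{-hg}|w-w'|
\end{equation}
whenever $w$ and $w'$ are within $c_0e^{-hg}$ of $z_j$.

\begin{lemma}\label{lem:tan}
Assume \eqref{H1} and \eqref{H2}, and fix $R_1>0$. For $z\in U$, $x\in\A$, $u\in D^n$ and $1\le g\le n$,
\begin{align*}
\PP\bigl(v:P_v(z)\in x+z^nB_{R_1}\bigr)&\lesssim W^n,\\
\PP\bigl(v:P_v(z)\in x+z^nB_{R_1},\ (u,v)\text{ is $g$-tangent at }z\bigr)&\lesssim e^{-\eta g}W^n .
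\end{align*}
\end{lemma}

\begin{proof}
The first set is covered by $O(1)$ $0$-fibres, which gives the first bound. For the second, fix one of these fibres and the coordinate $j$ in which tangency occurs. Truncating $v$ to its first $g$ letters changes $P_v'(z)_j$ by $O(g|z_j|^g)$. Any two of the resulting prefixes are thus related by $\sim^j_{z,Cg}$. By Lemma \ref{lem:basic}(b), these prefixes have total probability $O(g^{2d}e^{-2\eta g}W^g)$. Given the prefix, the rest of $v$ lies in a $0$-fibre, of probability $O(W^{n-g})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exp}}

By Proposition \ref{prop:tan}, it remains to show that $\omega_0=0$ almost everywhere. Fix $\omega_*>0$, and assume \eqref{H1} and \eqref{H2} with $\omega\ge\omega_*$. We verify \eqref{eq:amp} for $j=0$ and $b=2$, again with a small structural $\eps_0$.

Let $V=V(z_*,n)$ and $g=\lceil(A+1)\eta^{-1}\log T\rceil$. Lemmas \ref{lem:her} and \ref{lem:tan} give, for $z\in V$,
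\begin{equation}\label{eq:pairs0}
\PP\bigl(\cH^0_{2n}(z,T)\bigr)\lesssim T^AW^{-2n}\,\PP(\mathcal P_z).
\end{equation}
Here $\mathcal P_z$ consists of the pairs $(u,v)\in D^{2n}\times\cG^2$ that satisfy $u\sim^0_{z,T}v$ and are not $g$-tangent at $z$.

Suppose that a pair belongs to $\mathcal P_z$ for some $z\in V$. Since $\eps_0$ is small, \eqref{eq:bilip} holds throughout $V$. The relation $u\sim^0_{z,T}v$ therefore holds on at most a fraction $O((Te^{hg})^dJ^n)$ of $V$. Moreover, $\Delta(z_*)\in z_*^nB_C$. For given $v$, this confines the value at $z_*$ of the length $n$ prefix of $u$ to a translate of $z_*^nB_{C'}$, an event of probability $O(W^n)$.

Averaging \eqref{eq:pairs0} now gives, for a structural $A'\ge A+1$,
\[
\avg_{z\in V}\PP\bigl(\cH^0_{2n}(z,T)\bigr)\le T^{A'}(J/W)^n\,\PP(\cG)^2=T^{A'}e^{-\omega n}\,\PP(\cG)^2 .
\]
This is \eqref{eq:amp} with $\gamma=\omega_*/6$. Hence $\omega_0\le\omega-\eps$ almost everywhere on $U$, where $\eps>0$ depends only on $\omega_*$ and the structural data.

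By Proposition \ref{prop:tan} and \eqref{eq:usc}, almost every $z$ lies in a rational ball satisfying \eqref{H1} and \eqref{H2}, for each rational $\omega>\omega_0(z)$. If $\omega_0(z)\ge\omega_*$, taking $\omega<\omega_0(z)+\eps$ places $z$ in one of countably many null sets. As $\omega_*>0$ was arbitrary, the theorem follows. \qed

\section{Uniform convergence (proofs)}\label{sec:unif}

In this section we assume \eqref{H1} and \eqref{H2}, where $\omega>0$ is a small structural constant to be chosen in Section \ref{sec:end}. By Theorem \ref{thm:exp} and \eqref{eq:usc}, for any such $\omega$ countably many balls $U$ with these properties cover almost all of $Z$.

Fix $R_1\ge R$ and a bounded Lipschitz function $\psi(z,x)$ on $U\times\A$ that vanishes for $|x|>R_1$ and satisfies $\int\psi(z,x)\,dx=0$. Put
\[
G_n(z,\cdot)=L_z^n\psi(z,\cdot).
\]
Then $G_n$ vanishes for $|x|>R_1$, and $|G_n|\lesssim e^{\omega n}$ by Lemma \ref{lem:tan}. We will show that $\|G_n(z,\cdot)\|_\infty$ decays exponentially for almost every $z\in U$.

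\subsection{Second moment estimates}

\begin{lemma}\label{lem:equi}
There is a structural $\sigma>0$ such that the following holds when $\omega\le\sigma$. Fix $R_2>0$ and a Lipschitz function $\chi$ with compact support in $U$. Let $\Theta(z,y)$ be a function on $U\times\A$ that vanishes for $|y|>R_2$ and has integral zero in $y$. Then, for $u,v\in D^n$,
\[
\Bigl|\int\chi(z)J(z)^{-n}\,\E\,\Theta\bigl(z,z^{-n}\Delta(z)\bigr)\,dz\Bigr|\lesssim\|\Theta\|e^{-2\sigma n},
\]
uniformly in $\Theta$. Here $\|\Theta\|$ is the sum of the supremum norm and the Lipschitz constant.
\end{lemma}

\begin{proof}
Let $n$ be large and $g=\lfloor\eps_1n\rfloor$, where $\eps_1=\log(1/\lambda)/((4d+4)h)$. Fix $(u,v)$. Let $Y$ be the set of $z$ in the support of $\chi$ at which $\Delta(z)\in z^nB_{R_2}$ and the pair is not $g$-tangent.

Choose a maximal $c_0e^{-hg}$-separated subset of $Y$. It has $O(e^{dhg})$ points. If $z\in Y$ is within $c_0e^{-hg}$ of one such point $z_*$, then \eqref{eq:bilip} gives
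\[
|z_j-z_{*j}|\le2R_2e^{hg}\bigl(|z_j|^n+|z_{*j}|^n\bigr).
\]
The right side is exponentially small, so $|z_j|^n\le2|z_{*j}|^n$. Thus $Y$ is covered by the boxes $z_*+z_*^nB_Q$, where $Q=6R_2e^{hg}$. For large $n$ these boxes are disjoint and contained in $U$.

On one box substitute $z=z_*+z_*^ny$. With $y_0=z_*^{-n}\Delta(z_*)\in B_{R_2}$,
\[
z^{-n}\Delta(z)=y_0+\Delta'(z_*)y+O(nQ^2\lambda^n).
\]
The integral over this box for our pair is therefore
\[
\chi(z_*)\int_{B_Q}\Theta\bigl(z_*,y_0+\Delta'(z_*)y\bigr)\,dy+O\bigl(\|\Theta\|nQ^{d+2}\lambda^n\bigr).
\]
The main term vanishes, since the affine image of $B_Q$ contains $B_{R_2}$. All the boxes together contribute
\[
O\bigl(\|\Theta\|ne^{(2d+2)hg}\lambda^n\bigr)=O\bigl(\|\Theta\|n\lambda^{n/2}\bigr).
\]

Outside the boxes, the integrand vanishes unless $\Delta(z)\in z^nB_{R_2}$ and the pair is $g$-tangent. After averaging over pairs, Lemma \ref{lem:tan} bounds this part by $O(\|\Theta\|e^{\omega n-\eta g})$. Take $\sigma=\min\{\eta\eps_1/3,\log(1/\lambda)/5\}$.
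\end{proof}

We use the lemma twice, with $\chi\ge1_{U'}$. First, take $\Theta(z,y)=\int\psi(z,x)\psi(z,x+y)\,dx$. Expanding the square gives
\begin{equation}\label{eq:L2}
\int_{U'}\|G_n(z,\cdot)\|_2^2\,dz\lesssim e^{-2\sigma n}.
\end{equation}

Second, we control collisions at a resolution finer than the word length. For $u,v\in D^\ell$ and $n\ge\ell$, let
\[
\Gamma_{\ell,n}(z)=J(z)^{-n}\,\PP\bigl(\Delta(z)\in z^nB_1\bigr).
\]
Let $q=n-\ell$, and choose a Lipschitz $\phi$ with $1_{B_1}\le\phi\le1_{B_2}$. The function $\Theta(z,y)=J(z)^{-q}\phi(z^{-q}y)-\phi(y)$ has integral zero and satisfies $\|\Theta\|\lesssim(q+1)e^{(d+1)hq}$. Apply Lemma \ref{lem:equi} at length $\ell$, and bound the term coming from $\phi(y)$ by Lemma \ref{lem:tan}. With $\eps_2=\min\{1,\sigma/((d+1)h)\}$, this gives
\begin{equation}\label{eq:Gamma}
\int_{U'}\Gamma_{\ell,n}(z)\,dz\lesssim e^{\omega\ell}\qquad\bigl(\ell\le n\le(1+\eps_2)\ell\bigr).
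\end{equation}

We also have, for each fixed $C$ and all $x\in\A$,
\begin{equation}\label{eq:shift}
\PP\bigl(\Delta(z)\in x+z^nB_C\bigr)\lesssim J(z)^n\,\Gamma_{\ell,n}(z).
\end{equation}
To see this, partition $\A$ into congruent cubes of diameter at most one, and let $\pi_i$ be the probability that $z^{-n}P_u(z)$ lies in cube $i$. The left side is $O(\sum\pi_i^2)$ by Cauchy--Schwarz, and $\sum\pi_i^2\le J^n\Gamma_{\ell,n}$.

\subsection{Squaring the volume of the bad set}

Define
\[
\beta_n(z,t)=\vol\{x:|G_n(z,x)|>t\}.
\]

\begin{lemma}\label{lem:square}
There are structural $A_2,\eps_3>0$ such that the following holds. Let $n$ be large, $n/2\le\ell\le n$, $T\ge ne^{\omega n}$ and $e^{-\eps_3n}\le t\le1/T$. Then there is an integer $g\ge1$, depending only on $t$, such that for all $z_*\in U'$,
\begin{equation}\label{eq:square}
\avg_{z\in V(z_*,n+g)}\beta_{n+\ell}(z,2Tt)\le t^{-A_2}\,\Gamma_{\ell,n}(z_*)\,\beta_n(z_*,t)^2 .
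\end{equation}
\end{lemma}

\begin{proof}
Let $g$ be the least integer with $\max(\lambda,e^{-\eta})^g\le t^2$. Then $e^{hg}$ is at most a structural power of $1/t$. Choose $\eps_3$ so small that $g\le\ell$ and $e^{hg}\le\lambda^{-n/4}$. Put $V=V(z_*,n+g)$ and
\[
E=\{x:|G_n(z_*,x)|>t\}\subset B_{R_1}.
\]

\emph{Step 1: the set $E$ serves for every $z\in V$.}
Write $x=P_u(z_*)+z_*^ny=P_u(z)+z^ny'$. If $y$ or $y'$ lies in $B_{R_1}$, then $|y-y'|\lesssim\lambda^g$. Also $J(z)^n/J(z_*)^n=1+O(\lambda^g)$. Lemma \ref{lem:tan} therefore gives
\[
|G_n(z,x)-G_n(z_*,x)|\lesssim e^{\omega n}\lambda^g\le t/n .
\]
So $|G_n(z,\cdot)|\le2t\,1_{B_{R_1}}+T\,1_E$ for large $n$. Applying $L_z^\ell$, we get
\[
|G_{n+\ell}(z,\cdot)|\le Tt+TH,\qquad H=L_z^\ell1_E .
\]
Thus $\beta_{n+\ell}(z,2Tt)\le\vol\{H>t\}$.

\emph{Step 2: removing tangent pairs.}
Expand $H^2$ as an expectation over pairs $u,v\in D^\ell$. Write $H^2=H_1+H_2$, where $H_2$ comes from the pairs that are $g$-tangent at $z$. By Lemma \ref{lem:tan},
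\[
H_2\lesssim e^{\omega\ell-\eta g}H\le tH/n .
\]
Hence $H_1\ge t^2/2$ wherever $H>t$. Put $\Psi(z)=z^{-\ell}\Delta(z)$ and $c_E(y)=\vol(E\cap(E-y))$. Integrating $H_1$ in $x$ yields
\begin{equation}\label{eq:H1}
\beta_{n+\ell}(z,2Tt)\le2t^{-2}J(z)^{-\ell}\,\E\bigl[c_E(\Psi(z));\ (u,v)\text{ not $g$-tangent at }z\bigr].
\end{equation}
Note that $c_E$ vanishes outside $B_{2R_1}$ and has integral $(\vol E)^2$.

\emph{Step 3: averaging over $V$.}
Suppose that a pair contributes to \eqref{eq:H1} at some $\tilde z\in V$. Then $|\Delta_j(z_j)|\lesssim|z_j|^\ell$ throughout $V$, and so
\[
\Psi_j'(z_j)=z_j^{-\ell}\bigl(\Delta_j'(z_j)-\ell\Delta_j(z_j)/z_j\bigr)=z_{*j}^{-\ell}\bigl(\Delta_j'(\tilde z_j)+O(n\lambda^\ell)\bigr).
\]
Here $|\Delta_j'(\tilde z_j)|>e^{-hg}$, which dominates the error term. Since $V$ is convex, $\Psi$ is injective on $V$, with Jacobian $\gtrsim e^{-dhg}J^{-\ell}$. Therefore
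\[
\int_Vc_E(\Psi(z))\,dz\lesssim e^{dhg}J^\ell\int_{\Psi(V)}c_E(y)\,dy .
\]

If $y\in\Psi(V)\cap B_{2R_1}$, then $\Delta(z)=z^\ell y$ for some $z\in V$. It follows that $\Delta(z_*)\in z_*^\ell y+z_*^nB_C$. For fixed $y$, this event has probability $O(J^n\Gamma_{\ell,n}(z_*))$ by \eqref{eq:shift}. The integral of \eqref{eq:H1} over $V$ is thus
\[
\lesssim t^{-2}e^{dhg}J^n\,\Gamma_{\ell,n}(z_*)\,(\vol E)^2 .
\]
Dividing by $\vol V\gtrsim e^{-hg}J^n$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:diag}}\label{sec:end}

Put $\theta=1+1/(1+\eps_2)$. Since $\theta<2$, there is a structural integer $I$ with
\[
\sigma(2/\theta)^I>12h .
\]
Given a large $m$, define $n_I=m$, $n_i=\lfloor n_{i+1}/\theta\rfloor$ and $\ell_i=n_{i+1}-n_i$ for $0\le i<I$. Then $\ell_i\le n_i\le(1+\eps_2)\ell_i$ and $n_0\ge\theta^{-I}m/2$. Set
\[
T=e^{2\omega m},\qquad t_i=(2T)^{i-I-1},\qquad Q=t_0^{-A_2}T^2,
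\]
\[
\zeta_0=t_0^{-2}e^{-\sigma n_0},\qquad\zeta_{i+1}=Q\zeta_i^2 .
\]
None of $\sigma,\theta,I,A_2,\eps_3$ depends on $\omega$. We can therefore fix a structural $\omega\in(0,\sigma]$ such that, for large $m$,
\[
t_0\ge e^{-\eps_3n_0},\qquad Q\zeta_0\le e^{-\sigma n_0/2},\qquad T^{2d}\le e^{hm}.
\]

We claim that, outside a subset of $U'$ whose volume is exponentially small in $m$,
\begin{equation}\label{eq:ind}
\beta_{n_i}(z,t_i)\le\zeta_i\qquad(0\le i\le I).
\end{equation}
For $i=0$ this follows from \eqref{eq:L2} and Markov's inequality. By \eqref{eq:Gamma}, we have $\Gamma_{\ell_i,n_i}\le T$ outside a set of volume $O(e^{-\omega m})$. Let $Y$ be the set of $z\in U'$ where this bound holds and where \eqref{eq:ind} holds for $i$ but fails for $i+1$. For each $z_*\in Y$, Lemma \ref{lem:square} and Markov's inequality show that $Y$ occupies at most a fraction $1/T$ of $V(z_*,n_i+g)$. Lemma \ref{lem:cov} gives $\vol Y\lesssim1/T$, which proves the claim.

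Since $Q\zeta_I=(Q\zeta_0)^{2^I}$, the last case of \eqref{eq:ind} implies
\begin{equation}\label{eq:tiny}
\beta_m\bigl(z,1/(2T)\bigr)\le\exp\bigl(-\tfrac\sigma4(2/\theta)^Im\bigr)\le e^{-3hm}.
\end{equation}
On the other hand, Lemma \ref{lem:tan} gives
\[
|G_m(z,x+z^my)-G_m(z,x)|\lesssim e^{\omega m}|y|\qquad(|y|\le1).
\]
If $|G_m(z,x)|>1/T$ at some point $x$, then $|G_m|>1/(2T)$ on $x+z^mB_{1/T^2}$. This box has volume $\gtrsim J^mT^{-2d}\ge e^{-2hm}$, which contradicts \eqref{eq:tiny}. By the Borel--Cantelli lemma, for almost every $z\in U$,
\begin{equation}\label{eq:decay}
\|G_m(z,\cdot)\|_\infty\le e^{-2\omega m}\qquad\text{for all large }m .
\end{equation}

Apply this to $\psi(z,\cdot)=L_z\varphi-\varphi$, for which $G_m=L_z^{m+1}\varphi-L_z^m\varphi$. By \eqref{eq:decay}, $L_z^m\varphi$ converges uniformly, with error at most $C_ze^{-2\omega m}$. The measures $L_z^m\varphi\,dx$ converge weakly to $(\int\varphi)\mu_{M_z}$. Taking first one function $\varphi$ of integral one, we see that $\mu_{M_z}$ has a continuous density $f_z$. For general $\varphi$ the limit is then $(\int\varphi)f_z$.

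Finally, $L_z^m\varphi$ has Lipschitz constant $O(e^{2hm})$. Hence, for all $m$,
\[
|f_z(x)-f_z(x')|\le C_z'\bigl(e^{-2\omega m}+e^{2hm}|x-x'|\bigr).
\]
Optimizing in $m$ shows that $f_z$ is H\"older continuous with exponent $\omega/(\omega+h)$. \qed

\section{General matrices and stable interior (proofs)}\label{sec:general}

\begin{lemma}\label{lem:transfer}
Let $D\subset\R^d$ be finite, and let $\mathcal E$ be a Borel set of $d\times d$ matrices. Suppose that $\{z:SM_zS^{-1}\in\mathcal E\}$ is null for every $\A$ and every linear isomorphism $S:\A\to\R^d$ such that $S^{-1}D$ satisfies (A1). Then $\mathcal E$ is null.
\end{lemma}

\begin{proof}
Almost every matrix has simple spectrum. Each such matrix is of the form $\Phi(S,z)=SM_zS^{-1}$ for one of finitely many choices of $\A$. Condition (A1) holds for almost every $S$, so $\Phi^{-1}(\mathcal E)$ is null by Fubini's theorem.

When $M_z$ has simple spectrum, its centralizer is $\{M_w:w\in\A\}$, and the commutators $[X,M_z]$ form a complementary subspace. Thus $\Phi$ is a submersion at these points. Under a submersion, a subset of the image with positive measure has a preimage of positive measure. The lemma follows.
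\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The measure $\mu_M$ depends weakly continuously on $M$, and its support is locally uniformly bounded. By the Arzel\`a--Ascoli theorem, the set of $M$ for which $\mu_M$ has a density with given H\"older exponent and constant is closed in $\mathcal M$. The exceptional set in the theorem is therefore Borel. If $M=SM_zS^{-1}$, then $|\det M|=J(z)$, and $\mu_M$ is the image under $S$ of the measure with matrix $M_z$ and digits $S^{-1}D$. Theorem \ref{thm:diag} and Lemma \ref{lem:transfer} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Openness was noted after the definition. Write $F(X)=\bigcup_a(a+MX)$. If $\overline G\subset F(G)$, then $F(G)\setminus\overline G$ is open and non-empty. So $\vol G<N|\det M|\vol G$, and hence $N|\det M|>1$.

For the converse, let $p$ be uniform. By Lemma \ref{lem:transfer}, it suffices to treat $M=M_z$ under (A1) and (A2). For each rational open ball, fix a non-negative Lipschitz function that is positive exactly on that ball. For almost every $z$, Theorem \ref{thm:diag} applies to all these functions.

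Choose a rational ball $O$ with $f_z>0$ on $\overline O$. Let $O'$ be the concentric ball of half the radius, and let $\varphi$ be the function attached to $O'$. By uniform convergence, $L_z^n\varphi>0$ on $\overline O$ for some $n\ge1$. This means that $\overline O\subset F^n(O')$.

Take concentric open balls $O=O_0,O_1,\dots,O_n=O'$ with strictly decreasing radii, and put $G=\bigcup_{i<n}F^i(O_i)$. For $1\le i<n$,
\[
F^i(\overline{O_i})\subset F\bigl(F^{i-1}(O_{i-1})\bigr)\subset F(G).
\]
Also $\overline{O_0}\subset F^n(O_{n-1})\subset F(G)$. Hence $\overline G\subset F(G)$.
\end{proof}

\appendix

\section{Two elementary estimates}

\subsection{Proof of Lemma \ref{lem:cov}}

Choose points $z^{(1)},z^{(2)},\dots$ of $Y$ successively, each outside the boxes $V(\cdot,n)$ of its predecessors. The smaller boxes $z^{(i)}+(z^{(i)})^nB_{1/4}$ are disjoint. Indeed, if two of them meet, their centres are within $\lambda^n/2$ of each other. Their corresponding side lengths then agree up to a factor of two, so the later centre lies in the box $V$ of the earlier one.

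The smaller boxes lie in $B_2$, and their volumes are bounded below for fixed $n$. Hence the process terminates. At that point the boxes $V(z^{(i)},n)$ cover $Y$ and have total volume $O(1)$. Summing the hypothesis over them proves the lemma. \qed

\subsection{Proof of Lemma \ref{lem:remez}}

There is an integer $k$ such that
\[
\max_{0\le i\le k}\,|\delta^{(i)}(w)|/i!\ \ge\ 1/k
\]
for every admissible $\delta$ and every $|w|\le\lambda$. Otherwise, a limit of counterexamples would be a power series with bounded coefficients and non-zero constant term that vanishes to infinite order at a point of the unit disc.

Let $\rho<1/k$ be small, fix $w\in S$, and put $c_i=\delta^{(i)}(w)/i!$. Define
\[
\tau=\min_{1\le i\le k}(\rho/|c_i|)^{1/i}.
\]
Since $|c_0|\le\rho$, some $i$ with $1\le i\le k$ has $|c_i|\ge1/k$. Thus $0<\tau\le(k\rho)^{1/k}$. Let $I_w$ be the closed ball of radius $\tau$ about $w$ in $\K_j$. Taylor's formula gives $|\delta|\lesssim\rho$ on $I_w$. It also gives, for $|y|\le1$,
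\[
\delta'(w+\tau y)=\frac\rho\tau\,q(y)+O(\tau^k),\qquad q(y)=\sum_{i=1}^k\frac{i\,c_i\tau^i}{\rho}\,y^{i-1}.
\]
As $\tau^k\le k\rho$, the condition $w+\tau y\in S$ implies $|q(y)|\lesssim\tau$.

By the choice of $\tau$, some coefficient of $q$ has modulus at least one. Factor $q(y)=c\prod_i(y-y_i)$ over $\C$. Then $|c|\prod_i\max(1,|y_i|)\ge2^{-k}$, and so
\[
|q(y)|\gtrsim\min\bigl(1,\min_i|y-y_i|\bigr)^k\qquad(|y|\le1).
\]
For small $\rho$, every $y$ with $|y|\le1$ and $w+\tau y\in S$ is therefore within $O(\tau^{1/k})$ of one of fewer than $k$ roots. Consequently
\[
\vol(S\cap I_w)\lesssim\rho^{1/k^2}\vol I_w .
\]
By the Besicovitch covering theorem, $S$ is covered by a subfamily of the balls $I_w$ with bounded overlap. Each of these balls lies in the set on the right side of the lemma, and summing over the subfamily finishes the proof. \qed

\end{document}
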